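\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand\Lc{\mathcal L}
\newcommand\Af{\mathfrak A}
\newcommand\Bf{\mathfrak B}
\newcommand\Hh{\widehat H}
\newcommand\Zb{\mathbb Z}
\newcommand\Cb{\mathbb C}

\title{Conformal defects of bounded entropy\\ lie in finitely many families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Conformal defects have been classified in only a few two-dimensional conformal field theories. We prove a finiteness theorem which holds in every unitary theory with discrete spectrum, in the functorial formulation, without any assumption of rationality or symmetry. The conformal defects, or boundary conditions, whose $g$-factor is below a given bound lie in finitely many finite-dimensional holomorphic families, and $g$ is constant on each family. Thus the values of $g$, and in particular the quantum dimensions of topological defects, form a discrete set. Moreover, only finitely many defects of bounded $g$ have no marginal field.

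The proof describes one boundary condition as a lattice gas on a nearby one. Scale invariance then becomes a holomorphic fixed point equation with compact derivative.
\end{abstract}

\tableofcontents

\section{Introduction}

Davydov, Kong and Runkel \cite{DKR} formulate a two-dimensional field theory with defects as a functor on surfaces with labelled defect lines, and they develop this formulation for topological defects. General conformal defects are left to their outlook, which records that the complete list was known only for the Ising and Lee--Yang models \cite{OA,QRW}. Folding turns defects into boundary conditions, and for these the situation is similar. They are classified for $c<1$ \cite{BPPZ} and for one free boson \cite{Fr,GR,Ja}. At larger central charge one controls those which preserve a rational chiral algebra \cite{Ca,FRS}, and certain deformations of them \cite{RS}, but not the set of all of them.

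Where a classification is out of reach, one can still ask for a finiteness theorem. The natural measure of size is the $g$-factor of Affleck and Ludwig \cite{AL}. Its logarithm is the boundary entropy, and for a topological defect it is the quantum dimension. Fix a unitary conformal field theory with discrete spectrum and a number $G$. We prove the following statements about its conformal boundary conditions, and hence about conformal defects (theorem \ref{thm:main} and corollary \ref{cor:main}).
\begin{enumerate}
\item The boundary states with $g\le G$ lie in finitely many finite-dimensional holomorphic families, on each of which $g$ is constant.
\item The $g$-factor takes only finitely many values below $G$.
\item Up to isomorphism, only finitely many boundary conditions with $g\le G$ have no marginal field.
\end{enumerate}

The general results on $g$ which we know of are inequalities. It decreases along renormalisation group flows \cite{FK}. It is bounded below in terms of the bulk theory; this was shown under a gap assumption in \cite{FKS} and without one in \cite{Imp}. Further bounds come from the numerical bootstrap \cite{CMW}. It is also well known that $g$ does not change under an exactly marginal deformation, see e.g.\ \cite{ERS}. None of this prevents a sequence of isolated boundary conditions with different entropies from accumulating. To exclude that, one has to show that \emph{all} boundary conditions near a given one solve finitely many analytic equations in finitely many unknowns.

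The obstacle is that different boundary conditions have different state spaces, with no useful identification between them. We therefore compare a boundary condition $b$ with a nearby reference condition $a$ on one and the same boundary. We divide the boundary into unit intervals and label each by $a$ or $b$. Inclusion--exclusion turns $b$ into a gas of polymers on $a$, with weights in a Banach space attached to $a$. Halving the lattice spacing gives an exact fixed point equation for these weights, and its derivative is compact.

The tools have familiar origins. Polymer expansions, reblocking and multiple reflections come from constructive field theory \cite{GJ,Br}. Holomorphic renormalisation maps on spaces of tensors are studied in \cite{KR}. Reduction to finite dimensions by a compact operator is the method of Kuranishi and Douady in complex geometry \cite{Ku,Do}.

Section \ref{sec:ft} gives the axioms, which we take as the definition of the theories in question, and draws the first consequences. Section \ref{sec:lattice} contains the lattice construction and section \ref{sec:finite} the finiteness theorem. We do not claim that every point of our families is a boundary condition, and our bounds are not effective. These two questions are taken up in section \ref{sec:outlook}.

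\section{Field theories with conformal defects}\label{sec:ft}

\subsection{World sheets and amplitudes}

We use Segal's axioms \cite{Se} with labelled boundaries. Fix a set $\Lc$ of labels. A \emph{world sheet} is a compact Riemann surface $M$ with corners, whose boundary has two parts. The \emph{gluing boundary} consists of circles and intervals with germs of holomorphic collars. The \emph{physical boundary} consists of circles and arcs, each labelled by an element of $\Lc$. In addition $M$ carries a conformal metric for which the physical boundary is geodesic and the collars are standard flat cylinders and strips.

\begin{defn}\label{def:cft}
A \emph{compact unitary CFT with conformal boundary conditions} $\Lc$ assigns a Hilbert space $H$ to the circle, and a Hilbert space $K_{ab}$ to the interval with end labels $a,b$. To a world sheet $M$ it assigns a vector $Q(M)$ in the Hilbert tensor product of the spaces of its gluing boundaries, with duals for in-going ones. Thus amplitudes are Hilbert--Schmidt operators. We require:
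\begin{itemize}
\item[(Q1)] Disjoint union corresponds to tensor product, and gluing to contraction. A Weyl transformation multiplies $Q(M)$ by a positive anomaly factor which does not depend on the labels.
\item[(Q2)] The mirror image of $M$ has the adjoint amplitude. Reversing an interval defines an anti-unitary map $K_{ab}\to K_{ba}$, $v\mapsto v^\dagger$, which commutes with $L_0$.
\item[(Q3)] $H$ carries two commuting unitary positive energy Virasoro representations of central charge $c>0$, and $K_{ab}$ carries one. The kernel of $D=L_0+\bar L_0$ on $H$ is spanned by a unit vector $\Omega$, and the disc amplitude is a positive multiple of $\Omega$. The flat cylinder of circumference $N$ and length $x$, and the flat rectangle of width $W$ and length $T$, have amplitudes
\[
e^{-xP_N}\ \text{ with }\ P_N=\tfrac{2\pi}{N}\big(D-\tfrac c{12}\big),
\qquad\text{and}\qquad
e^{-\frac{\pi T}{W}(L_0-c/24)} .
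\]
Rotations of the circle are generated by the spin $L_0-\bar L_0$, which is an integer.
\item[(Q4)] Insertions of finite energy vectors transform under changes of local coordinate by the usual Virasoro action. The unit half-disc with $v$ inserted at $x\in(-1,1)$ gives the state $e^{xL_{-1}}v$.
\end{itemize}
\end{defn}

Here $v\in K_{ab}$ is \emph{inserted} at a point of the physical boundary by removing a coordinate half-disc of small radius $r$ and using $r^{-L_0}v$ as in-going state. We divide by the anomaly factor which arises from adjusting the metric near the hole. In this normalisation the state $1_a\in K_{aa}$ of the empty half-disc is invisible, and $v\mapsto r^{L_0}v$ is the effect of shrinking a configuration by the factor $r$.

By (Q3) the spectra of $D$ and $L_0$ are discrete with finite multiplicities. We write $K^h_{ab}$ for the subspace of weight $h$. The \emph{marginal fields} of $b$ are the vectors in $K^1_{bb}$.

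The cylinder with one physical end labelled $b$ has amplitude $e^{-xP_N}B_b$. This defines the \emph{boundary state} $B_b$. It has spin zero and does not depend on $N$. We regard it as a vector in the completion $\Hh$ of $H$ for the norm $\|e^{-2\pi D}\xi\|$. The \emph{$g$-factor} is
\[
g_b=\langle\Omega,B_b\rangle .
\]
Cutting an annulus in its two directions gives the Cardy condition
\begin{equation}\label{eq:cardy}
\tr_{K_{ab}}e^{-\frac{\pi N}{W}(L_0-c/24)}=\langle B_b,e^{-WP_N}B_a\rangle .
\end{equation}

\begin{rem}\label{rem:folding}
(i) A conformal defect between two theories is a boundary condition for the product of the first with the mirror image of the second. Indeed, a world sheet of the product theory unfolds to its double along the physical boundary, and an interval unfolds to a circle with two marked points. Hence a reflection positive conformal theory with defects in the sense of \cite[Sec.\,2.3]{DKR}, with the Hilbert space properties above, gives an instance of definition \ref{def:cft}. The boundary state becomes the defect operator, and $K_{bb}$ becomes the space of defect fields.

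(ii) As in \cite{DKR}, one functor is defined on all labels, so any two boundary conditions may appear on the same world sheet. Boundary conditions with continuous open spectrum are excluded. We do not assume that $K^0_{bb}$ is one-dimensional.
\end{rem}

\subsection{Topological junctions}

By unitarity, a vector $e$ of weight zero is annihilated by $L_n$ for $n\ge-1$. By (Q4) its insertion depends neither on the position nor on the local coordinate. Moving $e$ onto a neighbouring insertion $v$ defines a product $ev$, and $v\mapsto ev$ commutes with $L_0$. The spaces $K^0_{ab}$ thus form a category with identities $1_a$ and involution $\dagger$. The numbers $\|e\|^2$ and $\langle 1,e^\dagger e\rangle$ are the same disc amplitude, so this is a $C^*$-category with finite-dimensional morphism spaces. We call $a$ and $b$ \emph{isomorphic} if there is a unitary $u\in K^0_{ab}$.

\begin{lem}\label{lem:iso}
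Two labels are isomorphic if and only if they have the same boundary state.
\end{lem}

\begin{proof}
Given a unitary $u$, insert $uu^\dagger=1_a$ on a boundary circle and move $u^\dagger$ around the circle. This shows $B_a=B_b$. Conversely, if $B_a=B_b$ then $K^0_{aa}$, $K^0_{ab}$, $K^0_{bb}$ have the same dimension by \eqref{eq:cardy}. Consider the $C^*$-algebra $\bigoplus_{x,y\in\{a,b\}}K^0_{xy}$, and let $m_i,n_i$ be the ranks of $1_a,1_b$ in its simple summands. Then $\sum m_i^2=\sum m_in_i=\sum n_i^2$. So $m_i=n_i$, and the two projections are equivalent.
\end{proof}

\subsection{Uniform bounds}

\begin{lem}\label{lem:bounds}
(i) For $x>0$ there is a constant $C_x$, independent of $b$, with $\|e^{-xD}B_b\|\le C_x\,g_b$.

(ii) For $\beta>0$ there is a constant $C_\beta$ with $\tr_{K_{ab}}e^{-\beta L_0}\le C_\beta\,g_ag_b$ for all $a,b$.

(iii) For a fixed surface $M$, the norm of $Q(M)$ is bounded uniformly over all labellings with $g\le G$.
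\end{lem}

\begin{proof}
All constants in this proof are independent of the labels. Put $\nu(x)=\|e^{-xD}B_b\|$. This function decreases with $x$. By \eqref{eq:cardy}, $\nu(x)^2$ equals $\tr_{K_{bb}}e^{-\pi^2L_0/x}$ up to a factor which depends only on $c$ and $x$, and this trace increases with $x$. Therefore $\nu(x')\le C_{x,x'}\,\nu(x)$ for all $x,x'>0$.

Let $M$ be the cylinder of circumference $2\pi$ and length $x$ with one physical end $b$, from which a small half-disc at the physical boundary has been removed. Contracting $Q(M)$ with $1_b$ gives a constant multiple of $e^{-xD}B_b$. Hence
\[
\nu(x)^2\le C\,\|1_b\|^2\,\|Q(M)\|^2 .
\]
By (Q2), both squared norms are amplitudes of doubles. The double of the half-disc is a disc, so $\|1_b\|^2$ is a fixed positive multiple of $g_b$. The double of $M$ is a torus with one hole labelled $b$. Cutting off a collar of the hole writes its amplitude as $\langle\xi,e^{-x'D}B_b\rangle$, where $x'>0$ and $\xi\in H$ do not depend on $b$. Thus $\nu(x)^2\le Cg_b\,\nu(x')\le C'g_b\,\nu(x)$, which proves (i).

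Part (ii) follows from (i) and \eqref{eq:cardy}. For (iii), $\|Q(M)\|^2$ is the amplitude of the double of $M$ along its gluing boundary. The physical boundary of the double consists of circles with one label each. Cut off their collars and apply (i).
\end{proof}

Since $e^{-\pi D}$ is compact, part (i) shows that the boundary states with $g\le G$ form a relatively compact subset of $\Hh$. Part (ii) bounds the number of marginal fields by a constant times $g_b^2$. It also implies a lower bound on $g$, which is not new \cite{FKS,Imp}.

\subsection{Limits of boundary conditions}

The set $\Lc$ need not be closed under limits, but limits can be adjoined.

\begin{lem}\label{lem:limit}
Let $(b_j)$ be a sequence of labels with bounded $g$-factors, and fix a free ultrafilter on the indices. The theory extends to one with an additional label $b_\infty$, such that the weights and amplitudes involving $b_j$ converge along the ultrafilter to those involving $b_\infty$. The amplitudes converge in Hilbert--Schmidt norm, after identifying state spaces by means of eigenbases. In particular $B_{b_\infty}=\lim B_{b_j}$.
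\end{lem}

\begin{proof}
Take a pair of labels from $\Lc\cup\{b_\infty\}$ and replace $b_\infty$ by $b_j$. Embed the resulting state space into $\ell^2$ by an orthonormal eigenbasis, with weights $h^j_1\le h^j_2\le\cdots$. (If the space is zero, set all weights equal to $\infty$.) By lemma \ref{lem:bounds}\,(ii), $h_i^j\to\infty$ as $i\to\infty$, uniformly in $j$. Let $h_i=\lim_jh^j_i\in[0,\infty]$. The new state space is spanned by the basis vectors with $h_i<\infty$.

Every world sheet has collars. So its amplitude is obtained from that of a slightly smaller world sheet by applying $e^{-\epsilon L_0}$ or $e^{-\epsilon D}$ at each gluing boundary. By lemma \ref{lem:bounds}\,(iii) the amplitude of the smaller world sheet is bounded uniformly in $j$. The amplitudes therefore lie in a norm compact set and converge along the ultrafilter, and the limit is supported on the new state spaces.

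On vectors of bounded weight, the operators $L_n$ are bounded, and the series $e^{xL_{-1}}$ converges, uniformly in $j$, because their norms are controlled by $c$ and the weight. Define $L_n$ and $\dagger$ by the limits of their matrix elements. Each of (Q1)--(Q4) is now an identity between convergent expressions, and so holds in the limit.
\end{proof}

\section{A lattice description of nearby boundary conditions}\label{sec:lattice}

\subsection{Words and their norm}

A \emph{word} of length $T$ from $a$ to $b$ is a piece of straight physical boundary of length $T$ with finitely many insertions at interior points. Its first arc is labelled $a$, its last arc $b$, and the other arcs carry arbitrary labels. We also allow finite linear combinations of words with the same length and end labels.

Words can be concatenated. We write $w^\dagger$ for the reversed word, and $1_T$ for the word without insertions, whose label will be clear from the context. The word $\sigma w$ is $w$ shrunk by a factor two: positions are halved and each inserted vector $v$ is replaced by $2^{-L_0}v$.

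Let $w,w'$ have equal length. Denote by $Q_W(w,w')$ the amplitude of the flat rectangle of width $W$ with $w$ on one side and the mirror image of $w'$ on the other. It is linear in $w$ and antilinear in $w'$, and
\begin{equation}\label{eq:rules}
\begin{gathered}
Q_W(w_1w_2,w_1'w_2')=Q_W(w_1,w_1')\,Q_W(w_2,w_2'),\\
Q_W(w,w')^*=Q_W(w^\dagger,w'^\dagger),\qquad
Q_W(\sigma w,\sigma w')=Q_{2W}(w,w').
\end{gathered}
\end{equation}
A word $w$ of length $N$ with equal end labels can be closed to a circle. We define $[w]\in\Hh$ by letting $e^{-xP_N}[w]$ be the amplitude of the cylinder with this physical end. Then $[1_N]=B_b$ for the label $b$, and
\begin{equation}\label{eq:cardy2}
[\sigma w]=[w],\qquad \tr Q_W(w,w')=\big\langle[w'],e^{-WP_N}[w]\big\rangle .
\end{equation}
Using the operator norm, we set
\[
|w|=\|Q_2(w,w)\|^{1/2}.
\]

\begin{lem}\label{lem:CS}
For $W\ge2$ we have $\|Q_W(w,w')\|\le|w|\,|w'|$.
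\end{lem}

\begin{proof}
Let $T$ be the common length. Put $u=(w^\dagger w)^m$, $u'=(w'^\dagger w')^m$ and $N=2mT$. We have $P_N\ge-\pi c/(6N)$. By \eqref{eq:cardy2} and the Cauchy--Schwarz inequality in $H$,
\[
\tr Q_W(u,u')\le e^{\pi c(W-2)/(6N)}\,\big(\tr Q_2(u,u)\big)^{1/2}\big(\tr Q_2(u',u')\big)^{1/2}.
\]
By \eqref{eq:rules}, the three traces are the $2m$-th powers of the Schatten $2m$-norms of $Q_W(w,w')$, $Q_2(w,w)$ and $Q_2(w',w')$. Take $2m$-th roots and let $m\to\infty$.
\end{proof}

It follows that $|\cdot|$ is a seminorm and that
\begin{equation}\label{eq:norm}
|ww'|\le|w||w'|,\qquad|w^\dagger|=|w|,\qquad|\sigma w|\le|w|,\qquad|1_T|\le\gamma^T,
\end{equation}
where $\gamma=e^{\pi c/96}$. Let $E^{ab}_T$ be the Banach space obtained by dividing the words of length $T$ from $a$ to $b$ by the null space and completing. If $w$ goes from $a$ to $a$, and $w1_s$ has length $N\ge1$ with $s>0$, then
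\begin{equation}\label{eq:state}
\|[w1_s]\|_{\Hh}^2\le\|e^{-P_N}[w1_s]\|^2=\tr Q_2(w1_s,w1_s)\le|w|^2\,\tr_{K_{aa}}e^{-\frac{\pi s}2(L_0-c/24)} .
\end{equation}
So concatenation, $\sigma$ and $w\mapsto[w1_s]$ extend to the completions.

\subsection{Rescaling is compact}

\begin{lem}\label{lem:compact}
For every label $a$ and all $p,q>0$, the map
\[
E^{aa}_T\to E^{aa}_{(T+p+q)/2},\qquad w\mapsto\sigma(1_p\,w\,1_q)
\]
is compact.
\end{lem}

\begin{proof}
Suppose not. Then there is a bounded sequence of words $w_j$ whose images have mutual distances bounded below. The operators $Q_4(w_j,1_T)$ are bounded by lemma \ref{lem:CS}, so we may assume that they converge weakly. Put $v_j=w_{j+1}-w_j$ and $u_j=1_pv_j1_q$, and let $S=T+p+q$ be the length of $u_j$. We will show that $X_j=Q_4(u_j,u_j)$ tends to zero in norm. As $\|X_j\|=|\sigma u_j|^2$, this is a contradiction.

The operators $Q_4(v_j,1_T)$ tend to zero weakly, and $Q_4(1_p,1_p)$ and $Q_4(1_q,1_q)$ are of trace class. Hence $Q_4(u_j,1_S)\to0$ in trace norm.

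Consider the closed words $y_j=u_j^\dagger u_j1_{3S}$ of length $N=5S$, and the vectors $\xi_j=e^{-2P_N}[y_j]$. The vectors $e^{-P_N}[y_j]$ are bounded in $H$, by the last two steps in \eqref{eq:state}. So $(\xi_j)$ is relatively compact, and each limit point $\xi$ lies in $e^{-P_N}H$.

Let $U_\tau$ be the rotation of the circle by the distance $\tau$. By \eqref{eq:cardy2}, $\langle U_\tau\xi_j,\xi_j\rangle$ is the amplitude of an annulus of width $4$ with a copy of $u_j^\dagger u_j$ on each side. For $2S<\tau<3S$ the two copies occupy disjoint stretches of the annulus. The amplitude is then the trace of a product of $Q_4(u_j,1_S)$ with uniformly bounded operators, and it tends to zero. Thus $\langle U_\tau\xi,\xi\rangle=0$ for $\tau$ in an interval.

This function of $\tau$ is real analytic, because $|L_0-\bar L_0|\le D$ and $\xi\in e^{-P_N}H$. It therefore vanishes at $\tau=0$, and $\xi=0$. We conclude that
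\[
\tr\big(X_j^*X_j\,Q_4(1_{3S},1_{3S})\big)=\|\xi_j\|^2\longrightarrow0 .
\]
Hence $X_jv\to0$ for each eigenvector $v$ of $L_0$. Finally, $X_j$ is a uniformly bounded operator times the compact operator $Q_4(1_q,1_q)$. So $\|X_j\|\to0$.
\end{proof}

\subsection{Polymers}

For the rest of this section we fix a reference label $a$, and write $\Af=K^0_{aa}$ with its $C^*$-norm. The letter $C$ denotes constants which depend only on the bulk theory and on $a$, and $C_b$ denotes constants which may also depend on $b$.

\begin{defn}\label{def:junction}
Let $0<\eta\le1$. An \emph{$\eta$-junction} from $a$ to $b$ is a finite energy vector $\psi\in K_{ab}$ with the following properties.
\begin{itemize}
\item[(J1)] On an interval of length $\frac32$, let the subscripts $0$ and $1$ denote insertion at the points $\frac14$ and $\frac54$. The four words
\[
\psi_0\psi_1^\dagger-1_{3/2},\qquad\psi_0-\psi_1,\qquad\psi^\dagger_1-\psi^\dagger_0,\qquad1_{3/2}-\psi_0^\dagger\psi_1
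\]
have norm at most $\eta$. The word of length $\frac12$ with $\psi$ at its midpoint, again denoted $\psi$, has norm at most $2\gamma$.
\item[(J2)] We have $2^{L_0}\psi=t\psi$ for some $t\in\Af$ with $\|t-1\|\le\eta$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:junction}
Given $G$ and $\eta$, there is a neighbourhood of $B_a$ in $\Hh$ such that every $b$ with $g_b\le G$ and with $B_b$ in this neighbourhood admits an $\eta$-junction.
\end{lem}

\begin{proof}
Otherwise there are labels $b_j$ without an $\eta$-junction such that $g_{b_j}\le G$ and $B_{b_j}\to B_a$. Adjoin their limit $b_\infty$ by lemma \ref{lem:limit}. All limits below are taken along the ultrafilter. By lemma \ref{lem:iso} there is a unitary $u\in K^0_{ab_\infty}$, and $e\mapsto eu$ is an isomorphism $\Af\to K^0_{ab_\infty}$.

Let $h>0$ be smaller than all positive weights in $K_{ab_\infty}$. Let $V_j\subset K_{ab_j}$ be the sum of the weight spaces with weight at most $h$. For almost all $j$ we have $\dim V_j=\dim\Af$, and the weights in $V_j$ tend to zero. Choose $\psi^j\in V_j$ converging to $u$. The space $V_j$ is invariant under $\Af$ and $L_0$, and the maps $\Af\to V_j$, $e\mapsto e\psi^j$, converge to an isomorphism. Hence for almost all $j$ we have $2^{L_0}\psi^j=t_j\psi^j$, with $t_j\to1$.

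The norms in (J1) converge to the corresponding norms for $u$. As $u$ is topological and unitary, the first four limits are zero. The word $u$ satisfies $|u|^2=|u^\dagger u|\le\gamma$, by \eqref{eq:rules} and \eqref{eq:norm}. So $\psi^j$ is an $\eta$-junction for almost all $j$, a contradiction.
\end{proof}

Let $\psi$ be an $\eta$-junction. We call the unit interval $[i-1,i]$ the \emph{site} $i$. For a finite set $I$ of sites, let $s(I)$ be the boundary which is labelled $b$ on $I$ and $a$ elsewhere, with $\psi$ at the left end and $\psi^\dagger$ at the right end of each connected component of $I$. Define
\begin{equation}\label{eq:mayer}
k(F)=\sum_{I\subset F}(-1)^{|F\setminus I|}\,s(I),\qquad\text{so that}\qquad s(I)=\sum_{F\subset I}k(F).
\end{equation}
The \emph{polymer} of size $n\ge1$ is $k_n=k(\{1,\dots,n\})$, regarded as a word on $[-\frac14,n+\frac14]$. Thus $k_n\in E^{aa}_{n+1/2}$. The first sum in \eqref{eq:mayer} factorises over the components of $F$. So $k(F)$ is obtained by placing $k_m$ on each component with $m$ sites and filling the rest with empty arcs labelled $a$. Between two polymers there is an empty arc of length at least $\frac12$.

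The same definitions apply on a circle with set of sites $\Zb/N$. There we have one more term, $k(\Zb/N)$, which is not a product of polymers.

\begin{lem}\label{lem:small}
We have $|k_n|\le(C\eta^{1/2})^n$. For even $N$ we have $\|[k(\Zb/N)]\|_{\Hh}\le C_b\,(C\eta^{1/2})^N$.
\end{lem}

\begin{proof}
In the sum defining $k_n$, fix which even sites belong to $I$, and sum over the odd sites. Each odd site, enlarged by $\frac14$ on both sides, then contributes one of the four words in (J1); which one is determined by its two neighbours. The remaining pieces are empty arcs of length $\frac12$ and at most one word $\psi^\dagger$. There are at least $n/2$ odd sites, and at most $2^{n/2}$ choices for the even ones. Now apply \eqref{eq:norm}. On the circle argue in the same way, and use one of the empty arcs in \eqref{eq:state}.
\end{proof}

\subsection{The fixed point equation}

For a constant $\lambda\ge2$, to be fixed below, consider the Banach space
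\[
\Bf=\Big\{k=(k_n)_{n\ge1}\ \Big|\ k_n\in E^{aa}_{n+1/2},\ \ \|k\|=\sup_n\lambda^n|k_n|<\infty\Big\}.
\]
Let $\mathcal O$ be the neighbourhood of $o=(0,1,1)$ in $\Bf\times\Af\times\Af$ consisting of all $(k,t,\tilde t)$ with
\[
\|k\|<\lambda^{-2},\qquad\|t-1\|<\lambda^{-4},\qquad\|\tilde t-1\|<\lambda^{-4}.
\]
By lemma \ref{lem:small}, an $\eta$-junction with small $\eta$ defines a point $(k,t,t^\dagger)\in\mathcal O$, which tends to $o$ as $\eta\to0$. For an arbitrary $k\in\Bf$ we define $k(F)$ by placing polymers on the components of $F$, as above.

Group the sites $1,\dots,2n$ into $n$ \emph{blocks} of two. For $F\subset\{1,\dots,2n\}$ let $\bar F$ be the set of blocks which meet $F$. The \emph{gaps} of $F$ are the stretches between consecutive components of $F$, together with those before the first and after the last component.

Let $I\supset\bar F$ be a set of blocks. Regard $k(F)$ as a word on $[-\frac12,2n+\frac12]$. Insert $t$ at the left end and $\tilde t$ at the right end of each component of $I$. These junctions are topological, and we place them, in their order, on the empty arc of the gap in which they lie. Call the resulting word $k(F;I)$, and set
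\begin{equation}\label{eq:R}
R(k,t,\tilde t)_n=\sum_{F\subset\{1,\dots,2n\}}\ \sum_{I\supset\bar F}(-1)^{n-|I|}\ \sigma\,k(F;I)\ \in E^{aa}_{n+1/2}.
\end{equation}

\begin{lem}\label{lem:R}
For sufficiently large $\lambda$ the following holds.

(i) $R$ is a holomorphic map $\mathcal O\to\Bf$, with $R(o)=0$.

(ii) The derivative of $R$ with respect to $k$ at $o$ is compact.

(iii) The point defined by an $\eta$-junction satisfies $k=R(k,t,t^\dagger)$.
\end{lem}

\begin{proof}
(i) Fix $F$. The sum over $I$ factorises over the gaps of $F$ and produces one element $e\in\Af$ in each gap. Suppose a gap contains $u$ blocks which are not in $\bar F$. Fix which of the second, fourth, \dots\ of these blocks belong to $I$, and sum over the others. Each of the others gives a factor $t\tilde t-1$, $0$ or $1-\tilde tt$, according to its neighbours. These factors have norm at most $3\lambda^{-4}$, and there are at least $u/2$ of them. Hence
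\[
\|e\|\le C^{u+1}\lambda^{-2u}.
\]
A polymer of size $m$ meets at most $m/2+1$ blocks, and $|k_m|\le\lambda^{-m-2}$. So every block, whether it lies in $\bar F$ or not, contributes a factor $\lambda^{-2}$.

As $\Af$ is finite-dimensional, an arc of length $\frac14$ with $e$ inserted has norm at most $C\|e\|$. There are at most $n+1$ gaps, the empty arcs have total length at most $2n+1$, and there are $4^n$ sets $F$. By \eqref{eq:norm},
\begin{equation}\label{eq:Rbound}
|R(k,t,\tilde t)_n|\le C^n\lambda^{-2n}\qquad\text{on }\mathcal O,
\end{equation}
with $C$ independent of $\lambda$. Choose $\lambda\ge2C$. Each component of $R$ is a continuous polynomial, and by \eqref{eq:Rbound} the truncations to finitely many components converge to $R$ uniformly. So $R$ is holomorphic.

At $t=\tilde t=1$ we have $e=0$ whenever $u>0$. Then only those $F$ contribute which meet every block. In particular $R(o)=0$.

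(ii) The terms linear in $k$ come from connected sets $F$ which meet every block. There are at most four of these. Each gives a term $\sigma(1_pk_m1_q)$ with $m\ge2n-2$ and $\frac14\le p,q\le\frac54$. By lemma \ref{lem:compact}, each component of the derivative is compact. The $n$-th component, weighted by $\lambda^n$, has norm at most $4\gamma^{5/2}\lambda^{2-n}$. So the derivative is a norm limit of compact operators.

(iii) Let $I\subset\{1,\dots,n\}$, and let $I'\subset\{1,\dots,2n\}$ be the union of the corresponding blocks. By (J2) we have $2^{-L_0}t\psi=\psi$. Hence $s(I)$ is obtained by inserting $t$ and $t^\dagger$ at the ends of the components of $s(I')$ and applying $\sigma$. Expanding each component by \eqref{eq:mayer} gives
\begin{equation}\label{eq:refine}
s(I)=\sum_{F:\,\bar F\subset I}\sigma\,k(F;I).
\end{equation}
Multiply by $(-1)^{n-|I|}$ and sum over $I$.
\end{proof}

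\begin{lem}\label{lem:kuranishi}
There is a finite-dimensional complex submanifold $\mathcal N$ of a neighbourhood of $o$ which contains all solutions of $k=R(k,t,\tilde t)$ in that neighbourhood.
\end{lem}

\begin{proof}
By lemma \ref{lem:R}\,(ii), the derivative of $k-R(k,t,\tilde t)$ with respect to $k$ at $o$ is a Fredholm operator. Compose the equation with a bounded projection onto the range of this operator. By the holomorphic implicit function theorem, the solutions of the projected equation near $o$ form a graph over the product of the kernel with $\Af\times\Af$.
\end{proof}

\subsection{Recovering the boundary state}

From now on $N$ runs through $2,4,8,\dots$. By \eqref{eq:state}, the formula
\[
z_N(k)=\sum_{F\subsetneq\Zb/N}[k(F)]
\]
defines a continuous polynomial map $\Bf\to\Hh$. Let $\Delta_N(k,t,\tilde t)$ be the analogue of \eqref{eq:R} on a circle with $N$ blocks, omitting the full set of sites:
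\[
\Delta_N(k,t,\tilde t)=\sum_{F\subsetneq\Zb/2N}\ \sum_{I\supset\bar F}(-1)^{N-|I|}\,[k(F;I)] .
\]
The proof of \eqref{eq:Rbound} applies to this sum. (For $F=\emptyset$, read the product of the junctions starting from the middle of an even block.) Each term contains an empty arc, so \eqref{eq:state} gives $\|\Delta_N\|_{\Hh}\le C^N\lambda^{-2N}$ on $\mathcal O$. We now fix $\lambda$ so large that lemma \ref{lem:R} holds, that $\lambda\ge2C$ for this constant too, and that $\lambda>\gamma^8$. Then the maps
\[
\beta_N=z_2+\Delta_2+\Delta_4+\dots+\Delta_{N/2}
\]
converge uniformly on $\mathcal O$ to a holomorphic map $\beta:\mathcal O\to\Hh$.

\begin{lem}\label{lem:state}
At the point defined by an $\eta$-junction from $a$ to $b$, with $\eta$ sufficiently small, we have $\beta_N=z_N$ for all $N$, and $\beta=B_b$.
\end{lem}

\begin{proof}
Apply \eqref{eq:mayer} to the full circle. This gives $B_b=z_N+[k(\Zb/N)]$. So $z_N\to B_b$ by lemma \ref{lem:small}.

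On the circle, \eqref{eq:refine} holds for every $I$, provided that for $I=\Zb/N$ we include the term $F=\Zb/2N$. Taking the alternating sum over $I$ gives $[k(\Zb/N)]=[k(\Zb/2N)]+\Delta_N$. Hence $z_{2N}-z_N=\Delta_N$.
\end{proof}

\section{Finiteness}\label{sec:finite}

We have placed all boundary conditions near $a$ in one finite-dimensional holomorphic family. It remains to cut this family down to pieces on which $g$ is constant. We only need to compute derivatives at points which come from actual boundary conditions.

\subsection{Tangent vectors and marginal fields}

Let $\Pi$ be the projection of $\Hh$ onto spin zero. For a label $b$, take the cylinder of circumference $1$ and remove a half-disc of radius $\frac14$ from its physical end. This defines a bounded map $\Psi_b:K_{bb}\to\Hh$, normalised like $[\,\cdot\,]$. Put
\[
\mathfrak m_b=\Pi\,\Psi_b(K^1_{bb}).
\]
This is the space of first order changes of $B_b$ obtained by integrating a marginal field around the boundary. We have
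\begin{equation}\label{eq:marg}
\dim\mathfrak m_b\le\dim K^1_{bb},\qquad\langle\Omega,\mathfrak m_b\rangle=0 .
\end{equation}
To see the second statement, let $J\in K^1_{bb}$. Then $L_1J=0$, because $L_{-1}$ annihilates $K^0_{bb}$, and so $J$ is primary. Thus $\langle\Omega,\Psi_bJ\rangle$ is a multiple of the one-point function of $J$ on the disc. This vanishes, as it is rescaled by the automorphisms of the disc which fix the insertion point.

For $w\in E^{bb}_T$ and $N>T$ set $\ell_N(w)=\Pi[w1_{N-T}]$. This does not depend on where $w$ is placed on the circle.

\begin{lem}\label{lem:expansion}
There are $\kappa>0$ and bounded linear maps $\pi_h:E_1^{bb}\to\Pi\Psi_b(K^h_{bb})$, one for each weight $h\le1$, such that
\[
\Big\|\ell_N(w)-\sum_{h\le1}N^{-h}\pi_h(w)\Big\|\le C_b\,N^{-1-\kappa}\,|w|\qquad(N=2,4,8,\dots).
\]
\end{lem}

\begin{proof}
Let $h_*$ be the smallest weight of $K_{bb}$ which exceeds $1$. First let $w$ be an actual word. Placed at the centre of the unit half-disc it gives a state $v\in K_{bb}$, and $\ell_N(w)=\Pi\Psi_b\big((4/N)^{L_0}v\big)$ for $N\ge4$. Expanding $v$ by weight, we find
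\begin{equation}\label{eq:formal}
\ell_N(w)=\sum_{h\le1}N^{-h}\pi_h(w)+O(N^{-h_*}),\qquad\pi_h(w)\in\Pi\Psi_b(K^h_{bb}).
\end{equation}
The error term may depend on $w$ in an uncontrolled way.

To make it uniform, consider the operator $\Sigma w=\sigma(1_{1/2}w1_{1/2})$ on $E_1^{bb}$. It is compact by lemma \ref{lem:compact}, and $\ell_{2^{j+1}}=\ell_2\circ\Sigma^j$. Choose $\rho=2^{-1-\kappa}$ strictly between $2^{-h_*}$ and $\frac12$, such that no eigenvalue of $\Sigma$ has modulus $\rho$. Let $P$ be the spectral projection for the eigenvalues of modulus greater than $\rho$. It has finite rank, and $\|\Sigma^j(1-P)\|\le C_b\rho^j$.

For an actual word $w$, the sequence
\[
j\ \longmapsto\ \ell_2(\Sigma^jPw)-\sum_{h\le1}2^{-(j+1)h}\pi_h(w)
\]
is an exponential polynomial whose bases all have modulus greater than $\rho$. By \eqref{eq:formal} it is $O(\rho^j)$, so it vanishes identically. Therefore $\pi_h(w)$ is a linear function of $Pw$, and $\pi_h$ extends to a bounded map with range in the same finite-dimensional space. The error term in the lemma is then $\ell_2(\Sigma^j(1-P)w)$, for $N=2^{j+1}$.
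\end{proof}

\begin{lem}\label{lem:tangent}
Let $k$ come from an $\eta$-junction from $a$ to $b$, and let $\dot k\in\Bf$. Suppose that the derivatives $\dot z_N$ of $z_N$ at $k$ in the direction $\dot k$ converge as $N\to\infty$. Then $\lim\Pi\dot z_N\in\mathfrak m_b$.
\end{lem}

\begin{proof}
In each term of $\dot z_N$ one polymer $k_n$ is replaced by $\dot k_n$. Fix this polymer and its position. Its neighbouring sites are empty. By \eqref{eq:mayer}, the sum over all polymer configurations on the remaining sites is a single arc labelled $b$ which covers these sites (or nothing, if no site remains).

By \eqref{eq:norm} and \eqref{eq:state}, the terms with $n>N/8$ contribute at most $CN^2\gamma^N\lambda^{-N/8}\|\dot k\|$. This tends to zero because $\lambda>\gamma^8$.

For $n\le N/8$ we obtain a circle labelled $b$ which contains the word
\[
O_n=\psi^\dagger\,1_{1/2}\,\dot k_n\,1_{1/2}\,\psi\ \in E^{bb}_{n+5/2},\qquad|O_n|\le C\lambda^{-n}\|\dot k\| .
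\]
There are $N$ positions, which differ by rotations. Hence
\[
\Pi\dot z_N=N\sum_{n\le N/8}\ell_N(O_n)+o(1).
\]
Let $r_n$ be the power of two with $n+\frac52\le r_n<2n+5$. Extend $O_n$ by an empty arc to length $r_n$, and apply a power of $\sigma$ to obtain $w_n\in E_1^{bb}$. Then $|w_n|\le C(\gamma/\lambda)^n\|\dot k\|$ decays exponentially. For $N\ge32$ and $n\le N/8$ we have $N/r_n\ge2$ and $\ell_N(O_n)=\ell_{N/r_n}(w_n)$. Lemma \ref{lem:expansion} now gives
\[
\Pi\dot z_N=\sum_{h\le1}N^{1-h}v_h+o(1),\qquad v_h=\sum_{n\ge1}r_n^h\,\pi_h(w_n)\in\Pi\Psi_b(K^h_{bb}).
\]
The left hand side converges. So $v_h=0$ for $h<1$, and the limit is $v_1\in\mathfrak m_b$.
\end{proof}

\subsection{The finiteness theorem}

By a \emph{holomorphic family} we mean an irreducible complex analytic set $Y$ in an open subset of some $\Cb^d$, together with a holomorphic map $Y\to\Hh$. Its \emph{rank} is the largest rank of the derivative of this map at a smooth point of $Y$. We can now prove the main result.

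\begin{thm}\label{thm:main}
Consider a compact unitary CFT with a set $\Lc$ of conformal boundary conditions. Let $G>0$ and let $m\ge0$ be an integer. There are finitely many holomorphic families $\beta^{(i)}:Y_i\to\Hh$ such that

(i) if $b\in\Lc$ has $g_b\le G$ and $\dim K^1_{bb}\le m$, then $B_b$ lies in the image of one of the $\beta^{(i)}$;

(ii) the function $\langle\Omega,\beta^{(i)}\rangle$ is constant on $Y_i$;

(iii) each family has rank at most $m$.

\noindent
If $m\ge C_0G^2$, for a constant $C_0$ which depends only on the bulk theory, then the condition on $\dim K^1_{bb}$ in (i) holds automatically.
\end{thm}

\begin{proof}
The last statement is lemma \ref{lem:bounds}\,(ii). Call $b\in\Lc$ \emph{admissible} if it satisfies the two conditions in (i). The closure in $\Hh$ of the set of admissible boundary states is compact. It therefore suffices to treat a neighbourhood of one point of this closure. By lemma \ref{lem:limit} we may assume that this point is $B_a$ for a label $a$, and we apply section \ref{sec:lattice} to $a$.

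\medskip\noindent
\emph{Choice of the families.} Fix $\eta_0$ so small that, for $\eta\le\eta_0$, the points defined by $\eta$-junctions lie in $\mathcal N$ and satisfy lemma \ref{lem:state}. This is possible by lemmas \ref{lem:R}\,(iii) and \ref{lem:kuranishi}. Let $X\subset\mathcal N$ be the set of all points defined by $\eta_0$-junctions from $a$ to admissible labels. By lemmas \ref{lem:junction} and \ref{lem:small}, $o$ lies in the closure of $X$.

Let $\mathcal I$ be the ideal of those holomorphic germs on $\mathcal N$ at $o$ which vanish on $X$ near $o$. We use the standard local theory of analytic sets \cite{GuR}. The ideal $\mathcal I$ is radical and finitely generated, and its zero set has finitely many irreducible components $Y_1,\dots,Y_r$. In a suitably small neighbourhood of $o$, these have representatives whose smooth loci $Y_i^{\rm sm}$ are connected and dense, whose ideal sheaves are generated by finitely many functions, and whose union contains $X$. Set $\beta^{(i)}=\Pi\beta|_{Y_i}$.

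By lemma \ref{lem:junction}, every admissible $b$ with $B_b$ close enough to $B_a$ defines a point of $X$ in this neighbourhood. By lemma \ref{lem:state}, $\Pi\beta$ takes the value $B_b$ there. This proves (i).

\medskip\noindent
\emph{Density.} We claim:
\begin{equation}\label{eq:dense}
\text{a holomorphic function which vanishes on $X\cap Y_i^{\rm sm}$ vanishes on $Y_i$.}
\end{equation}
Let $f$ be such a function. Choose a germ $f'$ which vanishes on the other components and on the singular locus of $Y_i$, but not on all of $Y_i$. Then $ff'\in\mathcal I$. The ideal of the germ $Y_i$ is prime and contains $\mathcal I$, so it contains $f$. By the identity theorem, $f$ vanishes on the whole representative.

\medskip\noindent
\emph{Derivatives at points of $X$.} By lemma \ref{lem:state} and \eqref{eq:dense}, $z_N=\beta_N$ on $Y_i$ for every $N$. Let $y\in X\cap Y_i^{\rm sm}$ come from the label $b$, and let $(\dot k,\dot t,\dot{\tilde t}\,)$ be tangent to $Y_i$ at $y$. The derivatives of $z_N$ and $\beta_N$ in this direction agree. By Cauchy's estimate the latter converge to the derivative of $\beta$. So lemma \ref{lem:tangent} applies and shows
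\[
d\beta^{(i)}(T_yY_i)\subset\mathfrak m_b .
\]
By \eqref{eq:marg}, at every point of $X\cap Y_i^{\rm sm}$ the derivative of $\beta^{(i)}$ has rank at most $m$, and the derivative of $\langle\Omega,\beta^{(i)}\rangle$ is zero.

\medskip\noindent
\emph{Derivatives at all points.} Let $f_1,\dots,f_p$ generate the ideal sheaf of $Y_i$, and let $q$ be the codimension of $Y_i$ in $\mathcal N$. Holomorphic functions $\phi_0,\dots,\phi_l$ have linearly dependent differentials on $Y_i$ at a smooth point if and only if all the forms
\[
df_{j_1}\wedge\dots\wedge df_{j_q}\wedge d\phi_0\wedge\dots\wedge d\phi_l
\]
vanish at that point. The coefficients of these forms are holomorphic. By \eqref{eq:dense}, dependence on $X\cap Y_i^{\rm sm}$ therefore implies dependence on all of $Y_i^{\rm sm}$.

Taking $l=m$ and arbitrary scalar components of $\Pi\beta$ proves (iii). Taking $l=0$ and $\phi_0=\langle\Omega,\beta\rangle$ proves (ii), because $Y_i^{\rm sm}$ is connected and dense.
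\end{proof}

\subsection{Consequences for defects}

\begin{cor}\label{cor:main}
Fix a compact unitary CFT with a set of conformal boundary conditions, or two such bulk theories with a set of conformal defects between them as in remark \ref{rem:folding}. Let $G>0$.

(i) The $g$-factor takes only finitely many values in $[0,G]$.

(ii) There are only finitely many isomorphism classes with $g\le G$ and without marginal fields.

(iii) The quantum dimensions of the topological defects in the set form a closed discrete subset of the real line.
\end{cor}

\begin{proof}
For (i), apply theorem \ref{thm:main} with $m\ge C_0G^2$. For (ii), apply it with $m=0$. A family of rank zero is constant, so there are finitely many boundary states, and lemma \ref{lem:iso} applies. For (iii), the $g$-factor of a defect is the vacuum matrix element of its defect operator. For a topological defect this is the quantum dimension, cf.\ \cite[Rem.\,2.3]{DKR}.
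\end{proof}

\begin{rem}
(i) In \cite[Rem.\,2.3]{DKR} the Cardy condition is used to show that traces of defect operators in a topological field theory are integers, and it is noted that integrality fails in conformal field theory. By the corollary, discreteness survives in every compact unitary theory, and it extends to defects which are not topological.

(ii) A \emph{stable} boundary condition, one without relevant or marginal fields other than the identity, is covered by part (ii) of the corollary. So there are finitely many stable boundary conditions below any given entropy. Moreover, $g$ strictly decreases along non-trivial renormalisation group flows \cite{FK}. By part (i), the length of a chain of flows between elements of $\Lc$ is therefore bounded in terms of the initial value of $g$.

(iii) The free boson illustrates the features of the theorem. Its Dirichlet conditions form a family of positive dimension. At a rational radius there are families of simple boundary conditions which degenerate to direct sums \cite{GR}; this is why we had to allow $\Af\ne\Cb$. For two compact bosons, the branes along closed geodesics give infinitely many families of simple boundary conditions, with $g\to\infty$. So the bound $G$ cannot be dropped.
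\end{rem}

\section{Outlook}\label{sec:outlook}

We end with three questions which the argument leaves open.
\begin{enumerate}
\item Theorem \ref{thm:main} places the boundary conditions inside holomorphic families, but does not say which points of these families are boundary conditions. We expect that every point near $o$ which satisfies the natural reality condition defines one. If so, then for a maximal set $\Lc$ the space of boundary states with $g\le G$ would have finitely many connected components. A proof would have to construct the open state spaces from the polymer weights.

\item The number of families was obtained from compactness and the Noetherian property, and we have no estimate for it. A bound in terms of $G$ and bulk data would give a quantitative gap between entropies. It would also show how the picture degenerates as the bulk theory becomes non-compact.

\item Kontsevich and Soibelman \cite{KS} conjecture that unitary bulk theories with bounded central charge, and with a gap bounded below, form a compact space. One may ask whether that space has a local structure like the one found here. Our method needs a junction between two nearby boundary conditions, and the Cardy condition supplies it. In the bulk one would need a conformal defect between two nearby theories which is close to the identity defect, and the axioms do not obviously provide one.
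\end{enumerate}

\end{document}
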